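\documentclass[11pt]{article}

\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\Sp}{\mathbf S}
\newcommand{\fsw}{f_J^{\rm sw}}
\newcommand{\fin}{f_J^{\rm int}}
\newcommand{\nf}{n_{\rm f}}
\newcommand{\Pf}{P_{\rm f}}
\newcommand{\Pin}{P_{\rm int}}
\newcommand{\tO}{\widetilde O}
\newcommand{\ta}{\widetilde a}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The magnon interaction term in the free energy of the\\
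long-range quantum Heisenberg ferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the quantum Heisenberg ferromagnet on \(\Z^d\) with exchange comparable
to \(|z|^{-d-\sigma}\), where \(0<\sigma\leq\min\{2,d\}\), we determine the
first correction to the free-magnon free energy at low temperature and
fixed spin. It equals the first-order interaction term of spin-wave
theory. The remainder gains a power of the temperature and is uniform in
the field, including zero field. In two dimensions this adds an explicit
second term to the theorem of \cite{KlippelLR} throughout its range.
For every summable exchange whose support has rank at least two, we also
bound the error of the spin-wave pressure by the square of its zero-field
value, up to logarithms. The exponent two is optimal.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

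A cold ferromagnet carries a dilute gas of magnons, which is ideal to a
first approximation. Dyson \cite{Dyson1956} distinguished two departures
from ideal behaviour. One is kinematical: a spin \(S\) can be lowered only
\(2S\) times. The other is dynamical: each magnon weakens the exchange
felt by the others. He argued that only the second enters the
low-temperature expansion. At fixed spin there is no small coupling
constant, so a proof of such an expansion has to rest on diluteness alone.

For nearest-neighbour exchange, the leading ideal-gas term of the free
energy was established by Correggi, Giuliani and Seiringer in three
dimensions \cite{CGS2015}, by Napi\'orkowski and Seiringer in one
\cite{NS2021}, and by Klippel in two \cite{KlippelNN}, where
\cite{NS2021} had given one bound. Recent preprints of OpenAI prove
spontaneous magnetization for \(d\geq3\) \cite{OpenAIOrder} and, for
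\(d=3\), Bloch's law and its first lattice correction
\cite{OpenAIBloch,OpenAILattice}. That correction is still an ideal-gas
term. An interaction term appears in Benedikter's upper bound on the free
energy at large spin \cite{Benedikter2017}.

Our starting point is Klippel's theorem for long-range exchange
\cite{KlippelLR}. On \(\Z^2\), with an asymptotically radial tail
\(|z|^{-2-\sigma}\) and \(0<\sigma\leq2\), it states that the ratio of the
free energy to its free-magnon value tends to one. It leaves open the size
and the sign of their difference.

Long-range exchange should make this difference comparatively large.
If \(\varepsilon_J\) is the dispersion, the first-order interaction energy
of two magnons with momenta \(p,p'\) is proportional to
\(\varepsilon_J(p)+\varepsilon_J(p')-\varepsilon_J(p-p')\). For a quadratic
dispersion this is odd in \(p\), and its thermal average vanishes. For the
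dispersions \(|p|^\sigma\) and \(|p|^2\log(1/|p|)\) of power-law exchange
\cite{NT1995}, the average survives. Nakano and Takahashi kept the
corresponding quartic term in their approximate theory of the long-range
chain \cite{NTchain}. We prove that it gives the true second term.

Fix \(d\geq1\) and \(S\in\{\frac12,1,\frac32,\ldots\}\). Throughout,
\(J:\Z^d\to[0,\infty)\) is even and summable, with \(J(0)=0\). On
\(B_L=\{1,\ldots,L\}^d\), in a field \(h\geq0\), set
\[
 H_{L,J,h}:=\sum_{\{x,y\}\subset B_L}J(x-y)\bigl(S^2-\Sp_x\cdot\Sp_y\bigr)
 +h\sum_{x\in B_L}(S-S_x^3),
\]
and define the free energy per site by
\[
 f_J(\beta,S,h):=-\lim_{L\to\infty}\frac1{\beta L^d}
 \log\Tr e^{-\beta H_{L,J,h}}.
\]
We write \(t=\beta S\) and \(b=\beta h\). With
\(\varepsilon_J(p):=\sum_zJ(z)(1-\cos p\cdot z)\), the free-magnon term and
the interaction term are
\begin{align}
 \fsw&:=\frac1\beta\int_{[-\pi,\pi]^d}
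 \log\bigl(1-e^{-t\varepsilon_J(p)-b}\bigr)\frac{dp}{(2\pi)^d},
 \label{eq:fsw}\\
 \fin&:=-\frac12\sum_zJ(z)\Delta_J(z)^2,\qquad
 \Delta_J(z):=\int_{[-\pi,\pi]^d}
 \frac{1-\cos p\cdot z}{e^{t\varepsilon_J(p)+b}-1}\,\frac{dp}{(2\pi)^d}.
 \label{eq:fint}
\end{align}

Let \(\asymp\) denote two-sided bounds up to constants. Our long-range
hypothesis is
\begin{equation}
 J(z)\asymp|z|^{-d-\sigma}\quad\text{for all large }|z|,
 \qquad0<\sigma\leq\min\{2,d\}.
 \label{eq:power-law}
\end{equation}
It requires neither a radial tail nor positive nearest-neighbour bonds.
The thermal length is \(\ell:=t^{1/\sigma}\) for \(\sigma<2\) and
\(\ell:=(t\log t)^{1/2}\) for \(\sigma=2\).

\begin{theorem}[Two-term long-range free energy]
\label{thm:main}
Assume \eqref{eq:power-law}. There are \(\delta=\delta(d,\sigma)>0\) and
\(C=C(S,J)\) such that, for all sufficiently large \(\beta\),
\begin{equation}
 \sup_{h\geq0}\bigl|f_J-\fsw-\fin\bigr|\leq C\ell^{-2d-\sigma-\delta}.
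 \label{eq:main}
\end{equation}
At \(h=0\) one has \(-\fin\asymp\ell^{-2d-\sigma}\).
\end{theorem}

Thus at zero field and low temperature the free energy lies strictly below
its free-magnon value. In two dimensions, \(f_J/\fsw-1\) is of exact order
\(\beta^{-2/\sigma}\) for \(\sigma<2\) and \(\beta^{-1}(\log\beta)^{-2}\)
for \(\sigma=2\). Theorem~\ref{thm:coefficients} gives the constants.
Theorem~\ref{thm:general} drops all assumptions on the tail.

\subsection{Proof description}

We work on a torus of arbitrary size, compute the magnon density \(n\) as
a function of \(b\), and integrate. No localization into boxes is needed.
Let \(\rho\) be the return probability at time \(t\) of the walk with rates
\(J\). It measures the density of thermal magnons. The aim is to find \(n\)
with an error smaller than \(\rho^2\).

As in \cite{KlippelNN,KlippelLR}, we split each spin into spin-half
variables. Two equilibrium correlation inequalities then enclose the
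momentum distribution \(\gamma\) around \((1-2n)g\), where \(g\) is the Bose
distribution. The lower one is of the type introduced by Roepstorff
\cite{Roepstorff1977}. The upper one is energy--entropy balance
\cite{FannesVerbeure1977}, and its error is a correlation \(q\) of four spin
operators.

To bound \(q\), we first show that \(k\) given spins are all reversed with
probability \(O(n^k)\). This uses the stable polynomials of Borcea,
Br\"and\'en and Liggett \cite{BBL2009}, which were applied to a related
multipoint bound in \cite[Proposition~3.1]{OpenAIOrder}. We then derive a
differential inequality for the two-particle density. It is a thermal
counterpart of the one in \cite{CGS2015}, with the gradient term retained.
Testing it against a Green function controls \(q\) at order \(n^2\), up to
logarithms, with no regularity assumption on \(J\).

At order \(\rho^2\) there is a cancellation. The factor \(1-2n\) removes
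\(2n^2\) from the low momenta, and the occupation constraint returns the
same amount at high momenta. To see this we extend the wave function of one
magnon to the sites occupied by the others, in the spirit of the extension
in \cite{KlippelNN}, and prove Wick's rule at leading order. The two
correlation inequalities then agree, and their common value integrates to
\(\fin\). Very weak fields need a separate bound on \(n\), which we obtain
by halving the exchange on one distant annulus and comparing pressures.

\section{Model and further results}
\label{sec:results}

We first evaluate the interaction term in the plane. Assume
\begin{equation}
 d=2,\qquad0<\sigma\leq2,\qquad
 \lim_{|z|\to\infty}|z|^{2+\sigma}J(z)=J_\infty\in(0,\infty).
 \label{eq:radial}
\end{equation}
This class contains all the long-range kernels of \cite{KlippelLR}. For
\(\sigma<2\), put
\(\kappa_\sigma:=J_\infty\int_{\R^2}(1-\cos x_1)|x|^{-2-\sigma}dx\) and
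\[
 \cC_\sigma(b):=\frac{\kappa_\sigma^{-4/\sigma}}{2(2\pi)^4}
 \int_{\R^2}\int_{\R^2}
 \frac{|p|^\sigma+|p'|^\sigma-|p-p'|^\sigma}
 {(e^{|p|^\sigma+b}-1)(e^{|p'|^\sigma+b}-1)}\,dp\,dp'.
\]
At the marginal exponent, put
\[
 \cC_2(b):=\frac1{\pi^4J_\infty^2}\sum_{j,k\geq1}
 \frac{e^{-(j+k)b}}{j^2k}\log\Bigl(1+\frac jk\Bigr).
\]

\begin{theorem}[Interaction coefficients in a field]
\label{thm:coefficients}
Assume \eqref{eq:radial}. Then \(0<\cC_\sigma(b)<\infty\) for all
\(b\geq0\), and
\begin{align*}
 \lim_{\beta\to\infty}\ \sup_{h\geq0}
 \bigl|t^{1+4/\sigma}(f_J-\fsw)+\cC_\sigma(\beta h)\bigr|&=0,
 &&0<\sigma<2,\\
 \lim_{\beta\to\infty}\ \sup_{h\geq0}
 \bigl|(t\log t)^3(f_J-\fsw)+\cC_2(\beta h)\bigr|&=0,
 &&\sigma=2.
\end{align*}
\end{theorem}

For a general kernel, the small parameter is the return probability
\[
 I_J(t):=\int_{[-\pi,\pi]^d}e^{-t\varepsilon_J(p)}\frac{dp}{(2\pi)^d}.
\]
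By the rank of \(J\) we mean the rank of the subgroup generated by its
support.

\begin{theorem}[General summable exchange]
\label{thm:general}
Let \(J\) have rank \(k\geq2\), and put \(\rho=I_J(\beta S)\). For all
sufficiently large \(\beta\), one has \(-\beta\fsw(\beta,S,0)\asymp\rho\) and
\begin{equation}
 \sup_{h\geq0}\beta\bigl|f_J-\fsw\bigr|\leq C_{S,J}\,\rho^2\log^4(1/\rho).
 \label{eq:general}
\end{equation}
In particular, \(f_J/\fsw=1+O(\beta^{-k/2}\log^4\beta)\) at \(h=0\).
\end{theorem}

No moment condition is imposed. The rate also improves earlier ones at
finite range: the relative error is \(\beta^{-1/27}(\log\beta)^{17}\) in
\cite[Proposition~3.1]{KlippelLR}, against \(\beta^{-1}\log^4\beta\) here.

\begin{remark}[Sharpness and scope]
By Theorem~\ref{thm:main}, the left side of \eqref{eq:general} is of order
at least \(\rho^2\) for power laws with \(\sigma<2\). The exponent two is
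therefore optimal. We do not determine the best power of the logarithm or
the best \(\delta\). The proofs use \(tI_J(t)=O(1)\), so they do not cover
chains with \(\sigma>1\).
\end{remark}

\begin{remark}[An exactly solvable case]
For \(d=1\), \(S=\frac12\) and \(J(z)=z^{-2}\), the model is the
ferromagnetic Haldane--Shastry chain. Here
\(\varepsilon_J(p)=\pi|p|-p^2/2\), and the exact zero-field pressure is
\(\frac1{2\pi}\int_{-\pi}^\pi\log(1+e^{-t\varepsilon_J(p)/2})\,dp\)
\cite{EFG2012}. Expanding it gives
\(f_J-\fsw\sim-\zeta(3)\pi^{-4}t^{-3}\). Formula \eqref{eq:fint} gives the
same value, because \(\int_0^\infty\log^2(1-e^{-x})\,dx=2\zeta(3)\).
\end{remark}

\section{From correlation inequalities to the pressure}
\label{sec:finite}

We prove a finite-volume version of \eqref{eq:general} for spin one-half,
Proposition~\ref{prop:first}. Its constants do not depend on the volume or
on the shape of the kernel.

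Let \(V\) be a finite abelian group. Let \(c:V\to[0,\infty)\) be even, with
\(c(0)=0\), and put \(K:=\sum_zc(z)\). Place a spin one-half at each point.
Let \(T_{xy}\) exchange two spins, and set
\(a_x=|{\uparrow}\rangle\langle{\downarrow}|_x\) and \(n_x=a_x^*a_x\).
For \(b>0\), define
\[
 H:=\sum_{\{x,y\}}c(x-y)(1-T_{xy}),\qquad
 \cH:=H+b\sum_xn_x,\qquad
 P:=\frac1{|V|}\log\Tr e^{-\cH}.
\]
The Gibbs state \(\av\cdot\) of \(\cH\) is invariant under translations and
under the reflections \(x\mapsto z-x\). Its matrix elements in the
occupation basis are nonnegative. For an operator \(Y\), we always write
\[
 \|Y\|:=\av{Y^*Y}^{1/2}.
\]
Multiplication on the left by a contraction does not increase this norm.
Put \(n:=\av{n_x}=-\partial_bP\) and \(m:=1-2n\).

We write characters as \(e^{ip\cdot x}\) and use
\(\int F:=|V|^{-1}\sum_pF(p)\) and \(\check F(x):=\int Fe^{ip\cdot x}\).
For a family of operators, \(\widehat Y_p:=|V|^{-1/2}\sum_xe^{-ip\cdot x}Y_x\).
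For real \(\varphi\) on \(V\), set \(a(\varphi):=\sum_w\varphi(w)a_w\) and
\(\varphi_z(w):=\varphi(w)-\varphi(w-z)\). The free quantities are
\begin{gather*}
 \varepsilon(p):=\sum_zc(z)(1-\cos p\cdot z),\qquad
 u:=\varepsilon+b,\qquad g:=\frac1{e^u-1},\\
 \nf:=\int g,\qquad\Pf:=-\int\log(1-e^{-u}).
\end{gather*}

For \(x\ne y\), introduce
\[
 D_{xy}:=(1-n_y)a_x-(1-n_x)a_y,\qquad W_{xy}:=n_ya_x-n_xa_y.
\]
The first maps the singlet to a multiple of \(|{\uparrow\uparrow}\rangle\),
and the second maps \(|{\downarrow\downarrow}\rangle\) to a multiple of the
singlet. On two spins one checks that
\begin{equation}
\begin{gathered}
 a_x-a_y=D_{xy}+W_{xy},\qquad[a_x,1-T_{xy}]=D_{xy}-W_{xy},\\
 D_{xy}^*D_{xy}=1-T_{xy},\qquad W_{xy}^*W_{xy}=2n_xn_y,\qquad
 W_{xy}=-D_{xy}^*a_xa_y.
\end{gathered}
\label{eq:bond}
\end{equation}
Consequently
\begin{equation}
 [\widehat a_p,\cH]=u(p)\widehat a_p-\widehat R_p,\qquad
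 R_x:=2\sum_yc(x-y)W_{xy}.
 \label{eq:motion}
\end{equation}
The correlations that we need are
\[
 \gamma(p):=\av{\widehat a_p^*\widehat a_p},\qquad
 q(p):=\av{\widehat a_p^*\widehat R_p},\qquad
 \tau(z):=\av{n_0n_z},\qquad s(z):=\tfrac12\|D_{0z}\|^2,
\]
where \(z\ne0\). They satisfy
\begin{equation}
 \int\gamma=n,\qquad n=s(z)+\tau(z)+\av{a_0^*a_z},\qquad
 \frac{\av H}{|V|}=\sum_zc(z)s(z).
 \label{eq:singlet}
\end{equation}

Let \(A\geq1\) and \(0<\rho<1\), and put \(\Lambda:=\log(1/\rho)\). Assume
\begin{equation}
 K\leq\frac A\rho,\qquad
 \nf\leq\bar n:=A\rho\log(2+1/b)\quad\text{for }\rho^3\leq b\leq3\Lambda.
 \label{eq:hypothesis}
\end{equation}
In this section, constants depend only on \(A\), and \(\rho\) is small in
terms of \(A\). On the stated interval, \(\rho/2\leq\bar n\leq C\rho\Lambda\).

\begin{proposition}
\label{prop:first}
There is \(C_1\) such that, for
\(b_1:=C_1\rho^2\Lambda^4\leq b\leq3\Lambda\), one has \(n\leq2\bar n\) and
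\begin{equation}
 \int|\gamma-g|+\int\frac{|q|}{1+\varepsilon}
 \leq C\bar n^2\bigl(\Lambda^{3/2}+\Lambda b^{-1/2}\bigr).
 \label{eq:first}
\end{equation}
Moreover, \(|P-\Pf|\leq C\rho^2\Lambda^4\) for every \(b\geq\rho^3\).
\end{proposition}

We begin by showing that reversed spins do not cluster. A polynomial is
\emph{stable} if it has no zero with all variables in the open upper
half-plane. Positive rescaling of variables, identification of variables,
differentiation and real specialization take a stable polynomial to a
stable one or to zero \cite[Lemma~2.4]{Wagner2011}. We also use
\cite[Proposition~5.1]{BBL2009}: if the initial law of a symmetric exclusion
process on a finite set has a stable generating polynomial, then so does
its law at every later time.

\begin{lemma}
\label{lem:moments}
For every set \(X\) of \(k\geq1\) sites,
\(\av{\prod_{x\in X}n_x}\leq(2kn)^k\).
\end{lemma}

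\begin{proof}
We may assume \(kn\leq1/2\). Label basis vectors by their sets of reversed
spins. Then \(-H\) generates symmetric exclusion. Run this process for unit
time on the variables \(\mathsf v\) of the stable polynomial
\(\prod_x(\mathsf u_x+\mathsf v_x)\), and multiply each \(\mathsf v_x\) by
\(e^{-b}\). We obtain the stable polynomial
\[
 \sum_{\mathsf A,\mathsf B\subset V}
 \langle\mathsf B|e^{-\cH}|\mathsf A\rangle
 \prod_{x\notin\mathsf A}\mathsf u_x\prod_{y\in\mathsf B}\mathsf v_y.
\]
Setting \(\mathsf u_w=\mathsf v_w\) and taking the linear coefficient in
this variable performs the partial trace at \(w\). Do so for all
\(w\notin X\). Then set \(\mathsf u_x=1\) and \(\mathsf v_x=\mathsf v\) on
\(X\), and divide by \(\Tr e^{-\cH}\). The result
\(\sum_{j=0}^k\alpha_j\mathsf v^j\) has nonnegative coefficients and real
roots. Here \(\alpha_j\) is the sum of the entries in the \(j\)-particle
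block of the reduced density matrix on \(X\).

We have \(\alpha_0\geq1-kn\geq1/2\), and \(\alpha_1\leq k^2n\) because that
block is positive semidefinite. Write the polynomial as
\(\alpha_0\prod_{i=1}^k(1+\lambda_i\mathsf v)\) with \(\lambda_i\geq0\).
The arithmetic--geometric mean inequality gives
\(\av{\prod_Xn_x}=\alpha_k\leq\alpha_0(\alpha_1/k\alpha_0)^k\leq(2kn)^k\).
\end{proof}

In particular, \(\tau\leq16n^2\). Next, choose a joint eigenbasis of \(\cH\)
and the translations, with energies \(E_j\) and Gibbs weights \(\Gamma_j\).
To an operator \(Y\) associate the measure
\(\nu_Y:=\sum_{i,j}\Gamma_j|Y_{ij}|^2\delta_{E_j-E_i}\). The integrals of
\(1\), \(e^\omega\) and \(\omega\) against \(\nu_Y(d\omega)\) are
\(\|Y\|^2\), \(\|Y^*\|^2\) and \(\av{Y^*[Y,\cH]}\). Since
\(\omega\leq v-1+e^{\omega-v}\), we obtain the energy--entropy inequality
\begin{equation}
 \av{Y^*[Y,\cH]}\leq(v-1)\|Y\|^2+e^{-v}\|Y^*\|^2,\qquad v\in\R.
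 \label{eq:eeb}
\end{equation}
Define
\[
 \Sigma(p):=2\sum_zc(z)(1-\cos p\cdot z)\bigl(s(z)-\tau(z)\bigr)
 \geq-32n^2\varepsilon(p).
\]

\begin{lemma}
\label{lem:sandwich}
The function \(q\) is real. At every momentum, and for all \(v\geq0\),
\begin{gather}
 g(1+g)\Sigma\leq\gamma-mg\leq(1+g)q,\label{eq:sandwich}\\
 (u-v)\gamma\leq q+e^{-v},\qquad\gamma\leq\gamma(0)\leq(e^b-1)^{-1}.
 \label{eq:gamma-rough}
\end{gather}
\end{lemma}

\begin{proof}
Write \(\nu_p=\nu_{\widehat a_p}\). We have
\([W_{0z},a_0^*]=n_z(1-2n_0)-a_0^*a_z\), whose expectation is
\(s(z)-\tau(z)\) by \eqref{eq:singlet}. By reflection, \([W_{0z},a_z^*]\)
has the opposite expectation. Hence
\(\av{[\widehat R_p,\widehat a_p^*]}=\Sigma(p)\). Together with
\(\av{[\widehat a_p,\widehat a_p^*]}=m\) and \eqref{eq:motion}, this gives
\begin{equation}
\begin{aligned}
 \int d\nu_p&=\gamma,&\int(e^\omega-1)\,d\nu_p&=m,\\
 \int(\omega-u)\,d\nu_p&=-q,\qquad&
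 \int(\omega-u)(e^\omega-1)\,d\nu_p&=-\Sigma.
\end{aligned}
\label{eq:sum-rules}
\end{equation}
For all real \(\omega\),
\[
 (e^\omega-1)\bigl[g-g(1+g)(\omega-u)\bigr]\leq1.
\]
For \(\omega>0\) this is the tangent inequality at \(u\) for the convex
function \((e^\omega-1)^{-1}\). For \(\omega\leq0\) the left side is
nonpositive. Integration gives the lower bound in \eqref{eq:sandwich}.
The upper bound is \eqref{eq:eeb} with \(Y=\widehat a_p\) and \(v=u\).
For general \(v\geq0\), \eqref{eq:eeb} gives the first bound in
\eqref{eq:gamma-rough}.

Finally, \(\sum_xR_x=0\), so \(q(0)=\Sigma(0)=0\) and \(\gamma(0)=mg(0)\).
Since \(\av{a_x^*a_y}\geq0\), the function \(\gamma\) is largest at zero.
\end{proof}

It remains to control \(q\). For real even \(F\), we have
\(\int Fq=\av{a(\check F)^*R_0}\). For real even \(\varphi\),
\begin{align}
 \av{a(\varphi)^*R_0}&=\sum_zc(z)\av{a(\varphi_z)^*W_{0z}}\notag\\
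 &=2\sum_zc(z)\varphi_z(0)\tau(z)
 -\sum_zc(z)\av{D_{0z}^*a(\varphi_z)^*a_0a_z}.
 \label{eq:q-identity}
\end{align}
The first line uses the reflection \(x\mapsto z-x\). In the second line, the
first sum comes from the terms \(w=0,z\) of \(a(\varphi_z)\). The other
terms are rewritten by \eqref{eq:bond}. The sites \(w=0,z\) contribute
nothing to the last sum, because \(a_0D_{0z}=a_zD_{0z}=0\).

\begin{lemma}
\label{lem:collision}
Suppose that \(\rho^3\leq b\leq3\Lambda\) and \(n\leq3\bar n\). Then, for
every \(\kappa\geq\rho^3\),
\[
 \int\frac{|q|}{\varepsilon+\kappa}
 \leq C\bar n^2\bigl(\Lambda^{1/2}+\Lambda\kappa^{-1/2}\bigr).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:sandwich}, \(q\geq-32n^2\varepsilon g\). The negative part of
\(q\) therefore contributes at most \(32n^2\nf\). It suffices to bound
\(\av{a(G)^*R_0}\), where \(G\) is the kernel of
\((\varepsilon+\kappa)^{-1}\). This Green function satisfies
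\(0\leq G\leq G(0)\), \(\sum_xG(x)=1/\kappa\), and
\begin{equation}
 \sum_wc(x-w)\bigl(G(x)-G(w)\bigr)=\delta_{x,0}-\kappa G(x).
 \label{eq:green}
\end{equation}

We first estimate the exchange energy near a reversed spin. For distinct
\(x,w\ne0\), put \(\mathcal E(x,w):=\|n_0D_{xw}\|^2\), which is symmetric.
Let \(Y=a_0a_x\). The bond \(\{0,x\}\) commutes with \(Y\). By reflection,
the other bonds at \(0\) and at \(x\) contribute equally to the real number
\(\av{Y^*[Y,H]}\). Moreover,
\[
 a_x^*(D_{xw}-W_{xw})+\text{h.c.}=D_{xw}^*D_{xw}+n_x-n_w-2n_xn_w.
\]
It follows that
\[
 \av{Y^*[Y,H]}=\sum_{w\ne0,x}c(x-w)
 \bigl[\mathcal E(x,w)+\tau(x)-\tau(w)-2\av{n_0n_xn_w}\bigr].
\]
The field adds \(2b\tau(x)\geq0\). Hence \eqref{eq:eeb} with \(v=3\Lambda\)
bounds the left side by \(3\Lambda\tau(x)+\rho^3\).
Lemma~\ref{lem:moments} and \(K\bar n\leq C\Lambda\) now give
\begin{equation}
 \sum_{w\ne0}c(x-w)\bigl[\mathcal E(x,w)+\tau(x)-\tau(w)\bigr]
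 \leq C\Lambda\bar n^2,\qquad x\ne0.
 \label{eq:differential}
\end{equation}
Multiply by \(G(x)\), sum over \(x\ne0\), and move the difference from
\(\tau\) to \(G\). For \(x\ne0\), \eqref{eq:green} and \(G\leq G(0)\) give
\(\sum_{w\ne0}c(x-w)(G(x)-G(w))\geq-\kappa G(x)\). Therefore
\begin{equation}
 \sum_{x,w\ne0}c(x-w)G(x)\mathcal E(x,w)\leq C\bar n^2(1+\Lambda/\kappa).
 \label{eq:weighted-energy}
\end{equation}

Split \(G=\varphi+\varphi'\), where \(\varphi'=\min\{G,\rho^{10}\}\). Then
\(\|\varphi'\|_2^2\leq\rho^{10}/\kappa\), so \eqref{eq:gamma-rough} gives
\(\|a(\varphi')\|^2\leq\rho^{10}/(\kappa b)\leq\rho^4\). Since
\(\|R_0\|\leq CKn\), the contribution of \(\varphi'\) is at most
\(C\bar n^2\).

For \(\varphi\), use \eqref{eq:q-identity}. As
\(0\leq\varphi_z(0)\leq G(0)-G(z)\), the first sum is at most \(32n^2\) by
\eqref{eq:green}. For \(w\ne0,z\), reflection gives
\(\|a_wD_{0z}\|^2=\mathcal E(w,w-z)\). The modulus of the last sum is thus
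at most
\begin{equation}
 4n\sum_{x,w\ne0}c(x-w)|\varphi(x)-\varphi(w)|\,\mathcal E(x,w)^{1/2}.
 \label{eq:off-site}
\end{equation}
Put \(\psi:=\log\max\{1,\rho^{-10}G\}\), so that
\(0\leq\psi\leq13\Lambda\). If \(G(x)\geq G(w)\), then
\(\varphi(x)-\varphi(w)\) is bounded both by \(G(x)-G(w)\) and by
\(G(x)(\psi(x)-\psi(w))\). Hence
\[
 |\varphi(x)-\varphi(w)|^2
 \leq\bigl(G(x)+G(w)\bigr)\bigl(G(x)-G(w)\bigr)\bigl(\psi(x)-\psi(w)\bigr).
\]
Testing \eqref{eq:green} with \(\psi\) gives
\[
 \sum_{x,w}c(x-w)\bigl(G(x)-G(w)\bigr)\bigl(\psi(x)-\psi(w)\bigr)
 \leq2\psi(0)\leq26\Lambda.
\]
By Cauchy--Schwarz and \eqref{eq:weighted-energy}, the expression
\eqref{eq:off-site} is at most
\(C\bar n^2\Lambda^{1/2}(1+\Lambda/\kappa)^{1/2}\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:first}]
Suppose first that \(\rho^3\leq b\leq3\Lambda\) and \(n\leq3\bar n\). Put
\(v=3\Lambda\). Use \eqref{eq:sandwich} and \(g\leq1/u\) where
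\(\varepsilon\leq2v\), and \eqref{eq:gamma-rough} elsewhere. Since
\(\varepsilon g\leq1\), we obtain
\[
 -32n^2(1+g)\leq\gamma-mg\leq
 \Bigl(\frac1{\varepsilon+b}+\frac{3v}{\varepsilon+v}\Bigr)|q|+\rho^3.
\]
Also \(\int|mg-g|=2n\nf\). Lemma~\ref{lem:collision} with
\(\kappa=b,v,1\) gives \eqref{eq:first}.

If \(C_1\) is large, the right side of \eqref{eq:first} is at most
\(\bar n\) for \(b\geq b_1\). On \([b_1,3\Lambda]\), the bound
\(n\leq3\bar n\) therefore implies \(n\leq2\bar n\). At \(b=3\Lambda\) we
have \(n\leq2\rho^3\) by \eqref{eq:gamma-rough}. Continuity of \(n/\bar n\)
gives \(n\leq2\bar n\) on the whole interval.

For \(b\geq3\Lambda\), both \(P\) and \(\Pf\) lie in \([0,2\rho^3]\). The
integral of \eqref{eq:first} over \([b_1,3\Lambda]\) is at most
\(C\rho^2\Lambda^{5/2}\). On \([\rho^3,b_1]\) we use \(|n-\nf|\leq1\).
This proves the pressure bound.
\end{proof}

\section{General summable exchange}
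\label{sec:general}

We verify \eqref{eq:hypothesis} for an arbitrary kernel of rank at least
two, and pass to general spin. From now on constants may depend on \(S\)
and \(J\). We put \(\rho:=I_J(t)\), take \(t\) large, and then take \(L\)
large in terms of \(t\).

\begin{lemma}
\label{lem:return}
If \(J\) has rank \(k\geq1\), then
\(I_J(\theta t)\leq C\theta^{-k/2}I_J(t)\) for all \(\theta,t\geq1\).
\end{lemma}

\begin{proof}
The return probability depends only on the walk on the generated subgroup.
We may therefore assume that \(d=k\) and that this subgroup is \(\Z^k\).
Then \(\varepsilon_J\) has a positive minimum \(s_0\) on
\(\pi/2\leq|p|_\infty\leq\pi\). On the inner cube, use
\(\varepsilon_J(2p)\leq4\varepsilon_J(p)\). This gives
\(I_J(4t)\leq2^{-k}I_J(t)+e^{-4s_0t}\), and by iteration
\[
 2^{kj}I_J(4^jt)\leq I_J(t)+\sum_{i\geq1}2^{ki}e^{-4^is_0t}
 \leq I_J(t)+Ce^{-s_0t}.
\]
The set \(\{\varepsilon_J\leq s_0\}\) has positive measure, so
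\(e^{-s_0t}\leq CI_J(t)\). Monotonicity of \(I_J\) completes the proof.
\end{proof}

In rank at least two we thus have
\begin{equation}
 I_J(\theta t)\leq C\theta^{-1}I_J(t),\qquad\theta\geq1,\ t\geq2.
 \label{eq:return}
\end{equation}
This condition implies \(t\rho\leq C\). It also bounds the free-magnon
density:
\begin{equation}
 n_J:=\sum_{j\geq1}e^{-jb}I_J(jt)\leq C\rho\log(1+1/b).
 \label{eq:free-density}
\end{equation}

Put \(r=2S\) and \(V=(\Z/L\Z)^d\times\Z/r\Z\). Let \(J_L\) be the
periodization of \(J\), and set \(\lambda:=(2S+5)\|J\|_1\). Define
\begin{equation}
 c(z,i):=\frac{tJ_L(z)}r\quad(z\ne0),\qquad
 c(0,i):=\frac{t\lambda}r\quad(i\ne0).
 \label{eq:fibre-kernel}
\end{equation}
The bonds inside a fibre favour total spin \(S\). At a character \((p,j)\),
\begin{equation}
 \varepsilon(p,0)=t\varepsilon_J(p),\qquad
 \varepsilon(p,j)\geq t\lambda\quad(j\ne0).
 \label{eq:bands}
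\end{equation}
In the notation of Section~\ref{sec:finite}, the analogue of
\eqref{eq:fint} is
\[
 \Delta(z):=\int(1-\cos p\cdot z)\,g,\qquad
 \Pin:=\sum_{z\in V}c(z)\Delta(z)^2.
\]

\begin{lemma}
\label{lem:fibres}
Assume \eqref{eq:return}. The kernel \eqref{eq:fibre-kernel} satisfies
\eqref{eq:hypothesis} with \(A\) independent of \(t\) and \(L\). For every
\(b\geq\rho^3\),
\[
 \limsup_{L\to\infty}\Bigl(|rP+\beta f_J|+|r\Pf+\beta\fsw|
 +|r\Pin+\beta\fin|\Bigr)\leq C\rho^3.
\]
On \(0\leq b\leq\rho^3\), each of \(\beta f_J\), \(\beta\fsw\) and
\(\beta\fin\) varies by at most \(C\rho^3\).
\end{lemma}

\begin{proof}
Jensen's inequality gives \(\rho\geq e^{-t\|J\|_1}\). The bands \(j\ne0\)
therefore contribute \(O(\rho^4)\) to \(\nf\), \(\Pf\) and \(\Delta\). The
band \(j=0\) contributes Riemann sums for \(n_J/r\), \(-\beta\fsw/r\) and
\(\Delta_J/r\), which converge locally uniformly in \(b>0\). Since
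\(K\leq Ct\leq C/\rho\), the bound \eqref{eq:free-density} proves
\eqref{eq:hypothesis}. The claims for \(\Pf\) and \(\Pin\) follow as well,
using dominated convergence in \(z\) and \(t/r=\beta/2\).

Let \(Z_S\) be the spin-\(S\) partition function with kernel \(J_L\) on the
torus. Its Hamiltonian differs from \(H_{L,J,h}\) in operator norm by at
most \(CL^d\sum_zJ(z)\min\{1,|z|/L\}=o(L^d)\). Hence
\(L^{-d}\log Z_S\to-\beta f_J\). The symmetrizer of each fibre commutes with
\(\cH\), and the sector in which all fibres are symmetric contributes
exactly \(Z_S\) to \(\Tr e^{-\cH}\).

Consider the sector in which precisely the fibres over a set \(X\) are
orthogonal to the symmetric subspace. Each has internal energy at least
\(t\lambda\), because the sum of \(1-T\) over the pairs in a fibre equals
\(S(S+1)-S'(S'+1)\geq r\) at total spin \(S'<S\). Drop the other
nonnegative terms involving these fibres. Then restore spins \(S\) on \(X\)
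with their bonds, using \(S^2-\Sp_x\cdot\Sp_y\leq S(2S+1)\). The sector
contributes at most
\[
 \bigl(2^re^{-t\lambda+t(2S+1)\|J\|_1}\bigr)^{|X|}Z_S
 \leq(2^r\rho^4)^{|X|}Z_S.
\]
Thus \(Z_S\leq\Tr e^{-\cH}\leq(1+2^r\rho^4)^{L^d}Z_S\), which proves the
claim for \(P\).

Finally, the \(b\)-derivatives of \(\beta f_J\), \(\beta\fsw\) and
\(\beta\fin\) are bounded in modulus by \(2S\), \(n_J\) and
\(2n_J(1+n_J)/S\). For the last bound use \(\Delta_J\leq2n_J\) and
\(\varepsilon g\leq1\). Now integrate \eqref{eq:free-density}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Lemma~\ref{lem:return}, Lemma~\ref{lem:fibres} and
Proposition~\ref{prop:first} give \eqref{eq:general}. At zero field,
\(-\beta\fsw=\sum_{j\geq1}I_J(jt)/j\) lies between \(\rho\) and \(C\rho\).
Lemma~\ref{lem:return} also gives \(\rho\leq Ct^{-k/2}\).
\end{proof}

\section{The long-range interaction term}
\label{sec:long-range}

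Throughout this section assume \eqref{eq:power-law}. We control high
momenta in Subsection~\ref{subsec:high}, compute the density in
Subsection~\ref{subsec:wick}, and integrate it in
Subsection~\ref{subsec:integrate}.

Summation over dyadic shells gives, on \([-\pi,\pi]^d\),
\begin{equation}
 \varepsilon_J(p)\asymp\sum_zJ(z)\min\{1,|p|^2|z|^2\}\asymp
 \begin{cases}
 |p|^\sigma,&\sigma<2,\\
 |p|^2\log(2+1/|p|),&\sigma=2.
 \end{cases}
 \label{eq:symbol}
\end{equation}
It follows that \(t\varepsilon_J(p/\ell)\leq C\) for \(|p|\leq1\), and that
\begin{equation}
 t\varepsilon_J(p/\ell)\geq C^{-1}\min\{|p|^\sigma,|p|^{\sigma/2}\},
 \qquad|p|_\infty\leq\pi\ell.
 \label{eq:scaled-symbol}
\end{equation}
Hence \(\rho\asymp\ell^{-d}\) and \(\Lambda\asymp\log t\). Because
\(\sigma\leq d\), condition \eqref{eq:return} holds, also for \(d=1\). We use
the model \eqref{eq:fibre-kernel}, to which Proposition~\ref{prop:first}
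applies.

\subsection{High momenta}
\label{subsec:high}

In this subsection and the next, \(\rho\leq b\leq3\Lambda\). We write
\(X\lesssim Y\), or \(X=\tO(Y)\), if
\[
 |X|\leq C(\Lambda+\Lambda/b)^{C'}Y,
\]
where \(C'\) depends only on \(d\) and \(\sigma\).
Proposition~\ref{prop:first} then reads
\begin{equation}
 n+\nf\lesssim\rho,\qquad
 |P-\Pf|+\int|\gamma-g|+\int\frac{|q|}{1+\varepsilon}\lesssim\rho^2.
 \label{eq:input}
\end{equation}
We use two bounds repeatedly. For distinct sites \(x_i\) and \(j+k\leq3\),
Lemma~\ref{lem:moments} and the triangle inequality give
\begin{equation}
 \|n_{x_1}\cdots n_{x_j}a(\psi_1)\cdots a(\psi_k)\|
 \lesssim\rho^{(j+k)/2}\prod_i\|\psi_i\|_1.
 \label{eq:products}
\end{equation}
The commutator \([a(\varphi),a(\psi)^*]=\sum_w\varphi(w)\psi(w)(1-2n_w)\) has
operator norm at most \(\|\varphi\|_2\|\psi\|_2\). In particular,
\begin{equation}
 \|a(\psi)^*Y\|^2\leq\|a(\psi)Y\|^2+\|\psi\|_2^2\|Y\|^2.
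 \label{eq:creation}
\end{equation}

Fix a smooth even function \(\chi:\R^d\to[0,1]\), equal to one for
\(|p|\leq1\) and to zero for \(|p|\geq2\). For \(1\leq M\leq\ell\), let
\(\chi_M(p,j):=\chi(\ell p/M)\mathbf 1_{\{j=0\}}\). Put
\(\varphi^M:=\check\chi_M\) and \(a_x^M:=\sum_y\varphi^M(x-y)a_y\). The
kernel \(\varphi^M\) is constant on fibres. It is the periodization of a
fixed Schwartz function rescaled to length \(\ell/M\). Thus
\(\|\varphi_z^M\|_1\leq C\min\{1,M|z|/\ell\}\), where \(|z|\) is the length
of the spatial part of \(z\). With \eqref{eq:bands} and \eqref{eq:symbol},
we get
\begin{equation}
\begin{gathered}
 \|\varphi^M\|_1\leq C,\qquad
 \|\varphi^M\|_\infty+\|\varphi^M\|_2^2\leq CM^d\rho,\qquad
 \sum_zc(z)\|\varphi_z^M\|_1^2\leq CM^2,\\
 \varepsilon\leq CM^2\ \text{ where }\chi_M\ne0,\qquad
 \varepsilon\geq\frac{M^\sigma}{C\Lambda}\ \text{ where }\chi_M\ne1.
\end{gathered}
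\label{eq:cutoff}
\end{equation}
Put \(M_0:=\Lambda^{3/\sigma}\). For \(M\geq M_0\), we have \(\chi_M=1\) on
\(\{\varepsilon\leq3\Lambda\}\). Since
\(\varepsilon g(1+g)\leq(1+\varepsilon)g\), splitting at
\(\varepsilon=3\Lambda\) gives
\begin{equation}
 \int(1-\chi_M)(1+\varepsilon)g\leq C\Lambda\rho^3,\qquad
 \int\varepsilon g(1+g)\leq C\Lambda^2\rho.
 \label{eq:bose-tail}
\end{equation}
These two bounds hold on the larger interval \(\rho^3\leq b\leq3\Lambda\).

We first show that the thermal modes carry nearly all the exchange energy.
Write \(\bar\varphi=\varphi^{M_0}\) and \(\bar a_x=a_x^{M_0}\), and put
\[
 \eta(z):=\|D_{0z}-a(\bar\varphi_z)\|=\|D_{0z}-\bar a_0+\bar a_z\|.
\]

\begin{lemma}
\label{lem:leftover}
One has \(\sum_zc(z)\eta(z)^2\lesssim\rho^2\).
\end{lemma}

\begin{proof}
Let \(\varepsilon_*:=\min\{\varepsilon,3\Lambda\}\) and
\(Q:=\sum_p(\varepsilon_*(p)+b)\widehat a_p^*\widehat a_p\). This is the
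compression of a free-boson Hamiltonian to the states with at most one
particle per site. By min--max,
\(|V|^{-1}\log\Tr e^{-Q}\leq\Pf+2\rho^3\). The Peierls--Bogoliubov
inequality gives \(\log\Tr e^{-Q}\geq|V|P+\av{\cH-Q}\). With
\eqref{eq:singlet} and \eqref{eq:input}, we conclude that
\[
 \sum_zc(z)s(z)\leq\int\varepsilon_*\gamma+\tO(\rho^2)
 \leq\int_{\varepsilon\leq3\Lambda}\varepsilon\gamma+\tO(\rho^2).
\]
Expand the square defining \(\eta\). Using \(D_{0z}=a_0-a_z-W_{0z}\) and the
first line of \eqref{eq:q-identity}, we find
\[
 \frac12\sum_zc(z)\eta(z)^2=\sum_zc(z)s(z)
 -\int\varepsilon\,(2\chi_{M_0}-\chi_{M_0}^2)\gamma+\int\chi_{M_0}q.
\]
The first two terms together are at most \(\tO(\rho^2)\). So is the third,
by \eqref{eq:input} and \eqref{eq:cutoff}.
\end{proof}

Since \(n_0a_0=0\), the high-momentum part of \(a_0\) splits orthogonally as
\begin{equation}
 a_0-a_0^M=(1-n_0)(a_0-a_0^M)-n_0a_0^M.
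 \label{eq:split}
\end{equation}
The last term is forced by the occupation constraint. The other one is
negligible.

\begin{lemma}
\label{lem:high}
For \(2M_0\leq M\leq\rho^{-1/(d+2)}\),
\[
 \|(1-n_0)(a_0-a_0^M)\|^2\lesssim M^{-\sigma}\rho^2.
\]
\end{lemma}

\begin{proof}
Put \(\zeta_x:=(1-n_x)(a_x-\bar a_x)\). For \(x\ne y\),
\[
 (1-n_x)(1-n_y)(\zeta_x-\zeta_y)
 =(1-n_x)(1-n_y)(D_{xy}-\bar a_x+\bar a_y).
\]
This has norm at most \(\eta(x-y)\). Thus Lemma~\ref{lem:leftover} controls
the increments of \(\zeta\) between vacant sites. We extend \(\zeta\) to
occupied sites. Fix \(z_0\in\Z^d\) with \(J(z_0),J(2z_0)>0\), put
\(e=(z_0,0)\), and set
\[
 \xi_x:=\zeta_x+n_x\zeta_{x+e}=a_x-\bar a_x+n_xU_x,\qquad
 U_x:=\bar a_x+\zeta_{x+e}.
\]

To estimate \(\xi_0-\xi_z\), multiply it on the left by the projection onto
an occupation pattern of \(\{0,e,z,z+e\}\). If \(0\) and \(z\) are vacant, the
norm is at most \(\eta(z)\). If at least two sites are occupied, it is
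\(\tO(\rho^{3/2})\) by \eqref{eq:products}. If only \(0\) is occupied, the
difference becomes \(\zeta_e-\zeta_z\). We then use the vacant path
\(e,z+e,z\) when \(z\ne-e\), and the single step \(2e\) when \(z=-e\). The case
in which only \(z\) is occupied is the same after translation. Hence
\[
 \|\xi_0-\xi_z\|^2\lesssim\eta(z)^2+\eta(e)^2+\eta(2e)^2+\rho^3.
\]
We have \(c(e),c(2e)\geq K/C\) and \(K\rho\leq C\). Lemma~\ref{lem:leftover}
therefore gives
\[
 2\int\varepsilon\,\|\widehat\xi_p\|^2=\sum_zc(z)\|\xi_0-\xi_z\|^2
 \lesssim\rho^2.
\]
By \eqref{eq:cutoff},
\(\int(1-\chi_M)^2\|\widehat\xi_p\|^2\lesssim M^{-\sigma}\rho^2\). Since
\((1-\chi_M)\chi_{M_0}=0\), this says that
\begin{equation}
 \Bigl\|a_0-a_0^M+n_0U_0-\sum_x\varphi^M(x)n_xU_x\Bigr\|^2
 \lesssim M^{-\sigma}\rho^2.
 \label{eq:filled}
\end{equation}
By \eqref{eq:products}, \(\|n_xU_x\|^2\lesssim\rho^2\). For \(x\ne y\), the
same bound gives
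\[
 |\av{U_y^*n_yn_xU_x}|\leq\|n_xn_yU_y\|\,\|n_xn_yU_x\|\lesssim\rho^3.
\]
The squared norm of the sum in \eqref{eq:filled} is therefore
\(\tO(M^d\rho^3)\), and \(M^d\rho\leq M^{-\sigma}\). Remove this sum, and
multiply what remains on the left by \(1-n_0\).
\end{proof}

\subsection{Wick's rule and the magnon density}
\label{subsec:wick}

We now show that the four-point function is that of the ideal gas at
leading order. Put \(\alpha:=\sigma/(8d+8)\). Note that \(\check g\geq0\),
so \(\|\check g\|_1=g(0)\leq1/b\). Also
\(\|\check g\|_\infty=\nf\lesssim\rho\).

\begin{lemma}
\label{lem:wick}
Uniformly in \(x\ne y\) and \(v\ne w\),
\[
 \av{a_x^*a_y^*a_va_w}=\check g(x-v)\check g(y-w)
 +\check g(x-w)\check g(y-v)+\tO(\rho^{2+\alpha}).
\]
\end{lemma}

\begin{proof}
Take \(M=\rho^{-1/(4d+4)}\), so that \(M^{-\sigma/2}=\rho^\alpha\), and write
\(\ta=a^M\). For \(z\ne x\), equation \eqref{eq:split},
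Lemma~\ref{lem:high} and \eqref{eq:products} give
\(\|a_z(a_x-\ta_x)\|\lesssim\rho^{1+\alpha}\). For \(z=x\) this norm is
\(\tO(\rho)\), while \(\|\varphi^M\|_\infty\leq C\rho^\alpha\). Hence
\[
 \|a_xa_y-\ta_x\ta_y\|\leq\|a_y(a_x-\ta_x)\|+\|\ta_x(a_y-\ta_y)\|
 \lesssim\rho^{1+\alpha}.
\]
It is therefore enough to compute \(\av{\ta_x^*Y}\) for
\(Y:=\ta_y^*\ta_v\ta_w\).

Let \(\psi\) be the kernel of \(g\chi_M\) centred at \(x\), so that
\(\|\psi\|_1\lesssim1\). In the eigenbasis of Section~\ref{sec:finite},
\[
 \av{\ta_x^*Y}-\av{[Y,a(\psi)^*]}=\sum_{i,j}\overline{X_{ij}}\,Y_{ij},\qquad
 X_{ij}:=\Gamma_j\bigl(\ta_x+a(\psi)\bigr)_{ij}-\Gamma_ia(\psi)_{ij}.
\]
For each pair \(i,j\), at most one momentum \(p\) has
\((\widehat a_p)_{ij}\ne0\). Also \(1+g-ge^\omega=(1+g)(1-e^{\omega-u})\).
It follows that
\[
 \sum_{i,j}\frac{|X_{ij}|^2}{\Gamma_i+\Gamma_j}
 =\int\chi_M^2(1+g)^2\int_\R\frac{(1-e^{\omega-u})^2}{1+e^\omega}\,
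 \nu_p(d\omega).
\]
We have \(u\geq0\), and
\((1-e^\theta)^2/(1+e^\theta)\leq C(e^\theta-1-\theta)\) for all real
\(\theta\). By \eqref{eq:sum-rules},
\[
 \int_\R\bigl(e^{\omega-u}-1-(\omega-u)\bigr)\nu_p(d\omega)
 =q-\frac{\gamma-mg}{1+g}.
\]
The weighted sum of \(|X_{ij}|^2\) is thus \(\tO(M^2\rho^2)\), by
\eqref{eq:input} and \eqref{eq:cutoff}.

Next, \(\sum_{i,j}(\Gamma_i+\Gamma_j)|Y_{ij}|^2=\|Y\|^2+\|Y^*\|^2\) is
\(\tO(M^{3d}\rho^3)\). For \(Y\) this follows from \eqref{eq:creation} and
\eqref{eq:products}. For \(Y^*=\ta_w^*\ta_v^*\ta_y\), apply
\eqref{eq:creation}, commute \(\ta_w\) through \(\ta_v^*\), and apply
\eqref{eq:creation} again. Cauchy--Schwarz now yields
\[
 \av{\ta_x^*Y}=\av{[Y,a(\psi)^*]}+\tO(M^{1+3d/2}\rho^{5/2}).
\]

It remains to evaluate
\([Y,a(\psi)^*]=\ta_y^*\ta_v[\ta_w,a(\psi)^*]
+\ta_y^*[\ta_v,a(\psi)^*]\ta_w\). Here
\[
 [\ta_w,a(\psi)^*]=\sum_z\varphi^M(w-z)\psi(z)(1-2n_z).
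\]
Its scalar part is \(\check g(x-w)+\tO(\rho^3)\), by \eqref{eq:bose-tail}.
The absolute values of its coefficients sum to \(\tO(M^d\rho)\). Since
\(\ta_vn_z=n_z\ta_v+\varphi^M(v-z)a_z\), each expectation containing \(n_z\)
is \(\tO(M^d\rho^2)\) by \eqref{eq:products}. Finally,
\(\av{\ta_y^*\ta_v}=\check g(y-v)+\tO(\rho^2)\) by \eqref{eq:input}. This
gives the stated main term with a further error \(\tO(M^{2d}\rho^3)\). Both
errors are \(\tO(\rho^2/M)\), and \(1/M\leq\rho^\alpha\).
\end{proof}

Put \(\Sigma_0(p):=2\sum_zc(z)(1-\cos p\cdot z)\Delta(z)\). Then
\begin{equation}
 0\leq\Sigma_0\leq4\nf\,\varepsilon,\qquad
 -\partial_b\Pin=\int g(1+g)\Sigma_0.
 \label{eq:derivative}
\end{equation}

\begin{proposition}
\label{prop:density}
One has \(n=\nf-\partial_b\Pin+\tO(\rho^{2+\sigma\alpha/3})\).
\end{proposition}

\begin{proof}
Take \(M=\rho^{-\alpha/3}\), and put \(F:=1-(1-\chi_M)^2\). The claimed error
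is \(M^{-\sigma}\rho^2\). Since \(\rho\leq M^{-12(d+1)}\), it dominates each
of
\begin{equation}
 M\rho^{2+\alpha},\qquad M^{1+d/2}\rho^{5/2},\qquad M^{d+2}\rho^3.
 \label{eq:errors}
\end{equation}

We begin with the high momenta. By \eqref{eq:split} and
Lemma~\ref{lem:high},
\[
 \int(1-F)\gamma=\|a_0-a_0^M\|^2
 =\sum_{v,w\ne0}\varphi^M(v)\varphi^M(w)\av{a_0^*a_v^*a_0a_w}
 +\tO(M^{-\sigma}\rho^2).
\]
Insert Lemma~\ref{lem:wick}, and restore the terms with \(v=0\) or \(w=0\) at
a cost \(\tO(M^d\rho^3)\). The main term is
\(\nf\int\chi_M^2g+(\int\chi_Mg)^2=2\nf^2+\tO(\rho^3)\). On the other hand,
\(m\int Fg=\nf-2\nf^2+\tO(\rho^3)\). The two kinematical terms cancel, and
\begin{equation}
 n=\nf+\int F(\gamma-mg)+\tO(M^{-\sigma}\rho^2).
 \label{eq:cancellation}
\end{equation}
We estimate the integral from both sides by \eqref{eq:sandwich}.

By \eqref{eq:singlet} and \eqref{eq:input},
\(s(z)-\tau(z)=\Delta(z)+\tO(\rho^2)\) uniformly in \(z\). Thus
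\(\Sigma=\Sigma_0+\tO(\rho^2\varepsilon)\). With \eqref{eq:bose-tail} and
\eqref{eq:derivative}, we obtain the lower bound
\[
 \int F(\gamma-mg)\geq\int Fg(1+g)\Sigma=-\partial_b\Pin+\tO(\rho^3).
\]

For the upper bound, let \(\psi\) be the kernel of
\(F(1+g)=\chi_M(2-\chi_M)(1+g)\). By \eqref{eq:cutoff} and Parseval's
identity,
\[
 \sum_zc(z)\|\psi_z\|_1^2\lesssim M^2,\qquad
 \sum_zc(z)\bigl(\|\psi_z\|_2^2+\|\bar\varphi_z\|_2^2+|\psi_z(0)|\bigr)
 \lesssim M^{d+2}\rho.
\]
Evaluate \(\int F(1+g)q\) by \eqref{eq:q-identity}. The first sum there is
\(\tO(M^{d+2}\rho^3)\). In the last sum, replace \(D_{0z}\) by
\(a(\bar\varphi_z)\). By \eqref{eq:creation}, \eqref{eq:products} and
Lemma~\ref{lem:leftover}, this costs at most
\[
 \sum_zc(z)\eta(z)\|a(\psi_z)^*a_0a_z\|
 \lesssim\rho\Bigl(\sum_zc(z)
 \bigl(\rho^3\|\psi_z\|_1^2+\rho^2\|\psi_z\|_2^2\bigr)\Bigr)^{1/2}
 \lesssim M^{1+d/2}\rho^{5/2}.
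\]
We are left with
\[
 -\sum_zc(z)\sum_{v\ne w}\bar\varphi_z(v)\psi_z(w)\av{a_v^*a_w^*a_0a_z}.
\]
Inserting Lemma~\ref{lem:wick} costs \(\tO(M\rho^{2+\alpha})\). Restoring the
diagonal \(v=w\) in the main term costs \(\tO(M^{d+2}\rho^3)\). For any real
even \(\Phi\), with \(\varphi=\check\Phi\),
\[
 \sum_w\varphi_z(w)\check g(w)=-\sum_w\varphi_z(w)\check g(w-z)
 =\int\Phi g\,(1-\cos p\cdot z).
\]
Up to the errors \eqref{eq:errors}, \(\int F(1+g)q\) therefore equals
\[
 2\sum_zc(z)\Bigl(\int\chi_{M_0}g\,(1-\cos p\cdot z)\Bigr)
 \Bigl(\int Fg(1+g)(1-\cos p\cdot z)\Bigr).
\]
Since \(0\leq\chi_{M_0},F\leq1\), this is at most \(-\partial_b\Pin\). The
two bounds and \eqref{eq:cancellation} prove the proposition.
\end{proof}

\subsection{Weak fields and the free energy}
\label{subsec:integrate}

Proposition~\ref{prop:first} gives no density bound below
\(b_1=C_1\rho^2\Lambda^4\). This interval is slightly too long to be
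discarded. The next lemma shows that the density is still small on most
of it.

\begin{lemma}
\label{lem:weak-field}
For \(\rho^{9/4}\leq b\leq3\Lambda\), one has \(n\leq C\rho^{1/4}\).
\end{lemma}

\begin{proof}
Let \(\cA\subset V\) consist of the points whose spatial part has length
between \(\ell^{5/2}\) and \(2\ell^{5/2}\), and put
\(\mu:=\sum_{z\in\cA}c(z)\). By \eqref{eq:power-law},
\[
 \mu\asymp t\ell^{-5\sigma/2}\geq\frac{\rho^{3/2}}{C\Lambda},\qquad
 \frac{c(z)}\mu\leq C\rho^{5/2}\quad(z\in\cA).
\]
Let \(c'\) equal \(c/2\) on \(\cA\) and \(c\) elsewhere, and mark its
quantities by a prime. We have \(\varepsilon'\geq\varepsilon/2\) and
\(I_J(t/2)\leq C\rho\). Hence \(c'\) satisfies \eqref{eq:hypothesis} with a
larger fixed \(A\). Also \(0\leq\varepsilon-\varepsilon'\leq\mu\), so
\(\Pf'-\Pf\leq\mu\nf'\leq C\mu\rho\Lambda\). Apply the Peierls--Bogoliubov
inequality, and then Proposition~\ref{prop:first} to both kernels:
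\[
 \frac12\sum_{z\in\cA}c(z)s(z)\leq P'-P
 \leq C\mu\rho\Lambda+C\rho^2\Lambda^4.
\]
Average the middle identity in \eqref{eq:singlet} over \(\cA\) with weights
\(c/\mu\). The nonnegative numbers \(\av{a_0^*a_z}\) sum to
\(\gamma(0)\leq1/b\). Therefore
\[
 n\leq C\rho^{1/2}\Lambda^5+16n^2+C\rho^{5/2}/b\leq C_2\rho^{1/4}+16n^2.
\]
For small \(\rho\), this excludes the value \(n=2C_2\rho^{1/4}\). The claim
follows because \(n\) is continuous in \(b\) and is at most \(2\rho^3\) at
\(b=3\Lambda\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For \(b\geq3\Lambda\), each of \(P\), \(\Pf\) and \(\Pin\leq4K\nf^2\) is
\(O(\rho^3)\). Hence, for all \(b\geq\rho^3\),
\[
 |P-\Pf-\Pin|\leq C\rho^3
 +\int_{\rho^3}^{3\Lambda}|n-\nf+\partial_b\Pin|\,db.
\]
Choose \(\theta=\theta(d,\sigma)\in(0,1)\) so small that, for
\(b\geq\rho^\theta\), the factor hidden in Proposition~\ref{prop:density} is
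at most \(C\rho^{-\sigma\alpha/6}\). The interval \([\rho^\theta,3\Lambda]\)
then contributes at most \(C\Lambda\rho^{2+\sigma\alpha/6}\).

By \eqref{eq:derivative} and \eqref{eq:bose-tail},
\(|\partial_b\Pin|\leq C\Lambda^3\rho^2\) on the whole range of integration.
With \eqref{eq:first}, the interval \([b_1,\rho^\theta]\) contributes at most
\(C\Lambda^4\rho^{2+\theta/2}\). By Lemma~\ref{lem:weak-field}, the interval
\([\rho^3,b_1]\) contributes at most \(C\rho^{9/4}+C\rho^{1/4}b_1\).

The total is \(O(\rho^{2+\delta'})\) for some \(\delta'(d,\sigma)>0\),
uniformly in large \(L\). Lemma~\ref{lem:fibres} transfers this bound to
\(\beta|f_J-\fsw-\fin|\) for every \(h\geq0\). Since \(\rho\asymp\ell^{-d}\)
and \(\beta^{-1}\leq C\ell^{-\sigma}\log\ell\), we obtain \eqref{eq:main}.

It remains to find the size of \(\fin\). By \eqref{eq:scaled-symbol} and
\(\sigma\leq d\), uniformly in \(b\geq0\),
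\begin{equation}
 \ell^d\Delta_J(z)\leq C\min\bigl\{|z/\ell|^2,\log(2+|z/\ell|)\bigr\}.
 \label{eq:domination}
\end{equation}
Squaring and summing against \(J\) gives
\(-\fin\leq C\ell^{-2d-\sigma}\). At \(b=0\), the momenta \(|p|\leq1/\ell\)
alone give \(\Delta_J(z)\geq\ell^{-d}/C\) for \(\ell\leq|z|\leq2\ell\). This
yields the matching lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coefficients}]
As \(p\to0\), we have \(\varepsilon_J(p)\sim\kappa_\sigma|p|^\sigma\) for
\(\sigma<2\), and
\(\varepsilon_J(p)\sim\frac\pi2J_\infty|p|^2\log(1/|p|)\) for \(\sigma=2\).
For an exact power law this is \cite[Lemma~6.1]{KlippelLR}. It extends to
\eqref{eq:radial} by comparison, since finitely many bonds contribute only
\(O(|p|^2)\). Put \(\ell_*:=(\kappa_\sigma t)^{1/\sigma}\) for \(\sigma<2\),
and \(\ell_*:=(\frac\pi4J_\infty t\log t)^{1/2}\) for \(\sigma=2\). Then
\(t\varepsilon_J(p/\ell_*)\to|p|^\sigma\).

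Let \(t\to\infty\) along any sequence for which \(\beta h\) tends to some
\(b\in[0,\infty]\). By dominated convergence, using
\eqref{eq:scaled-symbol} and \eqref{eq:domination},
\begin{equation}
 -\ell_*^{4+\sigma}\fin\longrightarrow
 \frac{J_\infty}2\int_{\R^2}\frac{\Psi_b(x)^2}{|x|^{2+\sigma}}\,dx,\qquad
 \Psi_b(x):=\int_{\R^2}\frac{1-\cos p\cdot x}{e^{|p|^\sigma+b}-1}\,
 \frac{dp}{(2\pi)^2}.
 \label{eq:scaling}
\end{equation}
The limit is finite, continuous on \([0,\infty]\), and positive for
\(b<\infty\). The convergence is therefore uniform in \(h\). By
Theorem~\ref{thm:main}, we may replace \(\fin\) by \(f_J-\fsw\).

For \(\sigma<2\), integrate first in \(x\), using
\[
 J_\infty\int_{\R^2}
 \frac{(1-\cos p\cdot x)(1-\cos p'\cdot x)}{|x|^{2+\sigma}}\,dx
 =\kappa_\sigma\Bigl(|p|^\sigma+|p'|^\sigma
 -\frac{|p+p'|^\sigma+|p-p'|^\sigma}2\Bigr).
\]
The limit in \eqref{eq:scaling} becomes
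\(\kappa_\sigma^{1+4/\sigma}\cC_\sigma(b)\). For \(\sigma=2\), the Bose series
gives \(\Psi_b(x)=\sum_{j\geq1}e^{-jb}(4\pi j)^{-1}(1-e^{-|x|^2/4j})\), and
\[
 \int_{\R^2}\frac{(1-e^{-|x|^2/4j})(1-e^{-|x|^2/4k})}{|x|^4}\,dx
 =\frac\pi{4j}\log\Bigl(1+\frac jk\Bigr)
 +\frac\pi{4k}\log\Bigl(1+\frac kj\Bigr).
\]
The limit is then \((\pi J_\infty/4)^3\cC_2(b)\). Substituting \(\ell_*\)
completes the proof.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Benedikter2017}
N.~Benedikter,
Interaction corrections to spin-wave theory in the large-\(S\) limit of the
quantum Heisenberg ferromagnet,
\emph{Mathematical Physics, Analysis and Geometry} \textbf{20} (2017),
article no.~5.

\bibitem{BBL2009}
J.~Borcea, P.~Br\"and\'en and T.~M. Liggett,
Negative dependence and the geometry of polynomials,
\emph{Journal of the American Mathematical Society} \textbf{22} (2009),
521--567.

\bibitem{CGS2015}
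M.~Correggi, A.~Giuliani and R.~Seiringer,
Validity of the spin-wave approximation for the free energy of the
Heisenberg ferromagnet,
\emph{Communications in Mathematical Physics} \textbf{339} (2015), 279--307.

\bibitem{Dyson1956}
F.~J. Dyson,
General theory of spin-wave interactions; Thermodynamic behavior of an
ideal ferromagnet,
\emph{Physical Review} \textbf{102} (1956), 1217--1230 and 1230--1244.

\bibitem{EFG2012}
A.~Enciso, F.~Finkel and A.~Gonz\'alez-L\'opez,
Thermodynamics of spin chains of Haldane--Shastry type and one-dimensional
vertex models, arXiv:1204.3805 (2012).

\bibitem{FannesVerbeure1977}
M.~Fannes and A.~Verbeure,
Correlation inequalities and equilibrium states,
\emph{Communications in Mathematical Physics} \textbf{55} (1977), 125--131.

\bibitem{KlippelNN}
A.~Klippel,
Free-energy asymptotics of the two-dimensional quantum Heisenberg
ferromagnet, arXiv:2608.25506 (2026).

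\bibitem{KlippelLR}
A.~Klippel,
Finite- and long-range spin-wave free-energy asymptotics for the
two-dimensional quantum Heisenberg ferromagnet, arXiv:2610.10736 (2026).

\bibitem{NTchain}
H.~Nakano and M.~Takahashi,
Quantum Heisenberg chain with long-range ferromagnetic interactions at low
temperature, arXiv:cond-mat/9311034 (1993).

\bibitem{NT1995}
H.~Nakano and M.~Takahashi,
Magnetic properties of quantum Heisenberg ferromagnets with long-range
interactions, \emph{Physical Review B} \textbf{52} (1995), 6606--6610.

\bibitem{NS2021}
M.~Napi\'orkowski and R.~Seiringer,
Free energy asymptotics of the quantum Heisenberg spin chain,
\emph{Letters in Mathematical Physics} \textbf{111} (2021), article no.~31.

\bibitem{OpenAIOrder}
OpenAI,
Spontaneous magnetization in the quantum Heisenberg ferromagnet,
preprint, September 24, 2026, \url{https://github.com/openai/math}.

\bibitem{OpenAIBloch}
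OpenAI,
Bloch's law for finite-range Heisenberg ferromagnets in three dimensions,
preprint, October 5, 2026, \url{https://github.com/openai/math}.

\bibitem{OpenAILattice}
OpenAI,
The first lattice correction to Bloch's law,
preprint, October 5, 2026, \url{https://github.com/openai/math}.

\bibitem{Roepstorff1977}
G.~Roepstorff,
A stronger version of Bogoliubov's inequality and the Heisenberg model,
\emph{Communications in Mathematical Physics} \textbf{53} (1977), 143--150.

\bibitem{Wagner2011}
D.~G. Wagner,
Multivariate stable polynomials: theory and applications,
\emph{Bulletin of the American Mathematical Society} \textbf{48} (2011),
53--84.

\end{thebibliography}
\end{document}
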